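\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Rel}{\mathcal{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\kk}{\Bbbk}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}

\begin{document}

\title{KBSM of Seifert manifolds without closed essential surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that the Kauffman Bracket Skein Module (\emph{KBSM}) over $\Z[A^{\pm1}]$ of a compact oriented Seifert manifold without closed essential surfaces is free, and we find its rank when the manifold is closed. This extends the theorem of Dabkowski and Mroczkowski from $F_{0,3}\times S^1$ to its Dehn fillings, and proves Przytycki's torsion conjecture for all non-hyperbolic $3$-manifolds. The state sum used in the proof also shows that March\'e's conjecture fails for $F\times S^1$, where $F$ is closed of genus at least three.
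\end{abstract}

\section{Introduction}

\noindent The skein modules of Przytycki \cite{P1} and Turaev \cite{T1} carry the polynomial link invariants from $S^3$ to other $3$-manifolds. This paper concerns the one built on the Kauffman bracket, with integral coefficients. Throughout, $R=\Z[A^{\pm1}]$, $K=\mathbb{Q}(A)$, $q=A^2$ and $\delta=-q-q^{-1}$.

\begin{definition}
The \emph{KBSM} $\Sk(M)$ of an oriented $3$-manifold $M$ is the $R$-module generated by the isotopy classes of unoriented framed links in $M$, the empty link $\emptyset$ included, subject to the local relations
\[
L_+=AL_0+A^{-1}L_\infty,\qquad L\sqcup\bigcirc=\delta L .
\]
\end{definition}

\noindent The skein module over any other commutative ring, with any unit in the role of $A$, is obtained from $\Sk(M)$ by extension of scalars. We indicate extension of scalars by a subscript.

Call a closed two-sided surface \emph{essential} if it is incompressible (for a sphere: bounds no ball) and is not parallel to the boundary. Przytycki conjectured that $\Sk(M)$ is torsion free when $M$ contains no such surface (\cite[Problem 1.92(E)]{Ki}, \cite[Conjecture 4.3]{Oh}). Dabkowski and Mroczkowski \cite{DM} confirmed this for $F_{0,3}\times S^1$, where $F_{0,3}$ is a disk with two holes, by showing that the module is free. Among Seifert manifolds, freeness is also known for lens spaces \cite{HP1}, exteriors of $(2,2p+1)$ torus knots \cite{Bu1}, a family of prism manifolds \cite{Mr1}, the manifolds over a disk with exceptional fibers $(k_1,1),(k_2,1)$, $k_i\ge1$ \cite{LSW}, and, with complex coefficients, all torus knot exteriors \cite{Ma1}.

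The closest general results are the following two. Detcherry, Kalfagianni and Sikora \cite{DKS} proved that $\Sk(M)$ is finitely generated for closed Seifert manifolds without essential surfaces. They found its dimension over $K$ under hypotheses that make the character scheme reduced, which it need not be \cite{De}. Belletti and Detcherry \cite{BD} proved that an essential surface in a Seifert manifold always produces torsion.

Our main result (Theorem \ref{main}) is that \emph{the KBSM of a compact oriented Seifert manifold is free if and only if the manifold contains no closed essential surface}. If such a manifold $M$ is closed, it fibers over $S^2$ with three multiplicities $p_1,p_2,p_3\geq1$, and the rank is
\begin{equation}\label{rank}
\frac{|H_1(M;\Z)|+|H_1(M;\Z/2)|}{2}+\prod_{i=1}^3\Big\lfloor\frac{p_i}{2}\Big\rfloor+\prod_{i=1}^3\Big\lfloor\frac{p_i-1}{2}\Big\rfloor .
\end{equation}
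This is the formula of \cite{DKS}, now over $R$ and with no hypothesis on the $p_i$. By geometrization, Przytycki's conjecture is reduced to hyperbolic manifolds. We do not settle that case, and our proof does not exhibit a basis for the filled manifolds.

We describe $\Sk(F_{0,3}\times S^1)$ as a module over the skein algebra of its boundary by means of a state sum, and then compare the dimensions of the skein module of a filling over all fields. Along the way, the state sum gives irreducible counterexamples to a conjecture of March\'e (Proposition \ref{marche}).

\section{Diagrams of links in $F\times S^1$ and a state sum}

\noindent Let $F$ be a compact connected oriented surface. We use the diagrams of \cite{DM}: a link in $F\times S^1$ is drawn in $F$, with an arrow at each point where it crosses $F\times\{1\}$, pointing in the direction in which it rises. The framing is vertical. Two diagrams give the same framed link if and only if they are related by the framed Reidemeister moves and two further moves (\cite{DM}, \cite[Proposition 2.1]{DW}). The move $\Omega_4$ cancels two consecutive opposite arrows. The move $\Omega_5$ takes an arrow placed just after an overcrossing to the position just before it, and turns the crossing into an undercrossing.

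Let $a$ be one of the two sides of a curve in a diagram without crossings. Denote by $U_a$ the operation that inserts an arrow having the side $a$ on its left and multiplies by $A$. If $a'$ is the other side, $\Omega_4$ gives
\begin{equation}\label{sides}
U_aU_{a'}=q .
\end{equation}
Suppose that $D_0$ and $D_\infty$ agree outside a disk. Inside it, let $D_0$ consist of a left and a right strand with inner sides $1,2$, and let $D_\infty$ consist of a bottom and a top strand with inner sides $3,4$. Smoothing the crossing on both sides of $\Omega_5$ gives the \emph{band relation}
\begin{equation}\label{band}
(U_2-U_1^{-1})D_0=(U_3-U_4^{-1})D_\infty .
\end{equation}
Thus $\Sk(F\times S^1)$ is generated by diagrams without crossings, subject to $\Omega_4$, the band relation, and the rule that a small circle without arrows equals $\delta$.

Let $x$ be a fiber with the product framing, placed in the region on the side $a$ of a curve. Smoothing its crossing with that curve in the vertical annulus over the curve gives
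\begin{equation}\label{fiber}
x=U_a+U_a^{-1}.
\end{equation}
Since $\Sk(D^2\times S^1)=R[x]$, the part of a diagram lying in a disk is a polynomial in $x$.

The following is a version of Turaev's shadow formula \cite{T2} in which the color is a variable $u$. We write $\{v\}=v-v^{-1}$.

\begin{definition}
A \emph{level function} on a diagram $D$ without crossings assigns an integer $\ell(\Sigma)$ to each complementary region $\Sigma$, so that the levels on the two sides of any curve differ by $1$. If $D$ has $|D|$ components, the \emph{weight} of $\ell$ is
\[
(-1)^{|D|}\prod_{\Sigma}\{q^{\ell(\Sigma)}u\}^{\chi(\Sigma)}\prod_{\text{arrows}}A^{-1}\big(q^{\ell(\Sigma')}u\big)^{\ell(\Sigma')-\ell(\Sigma'')}\in K(u),
\]
where $\Sigma'$ and $\Sigma''$ are the regions to the left and to the right of the arrow.
\end{definition}

\begin{lemma}\label{weights}
Prescribe the levels outside the disk in which one of the three defining relations takes place. Then the two sides of the relation have the same total weight.
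\end{lemma}

\begin{proof}
The factors of two opposite arrows multiply to $1$. A small circle in a region of level $j$ contributes $-(\{qv\}+\{q^{-1}v\})/\{v\}=\delta$, where $v=q^ju$.

For \eqref{band}, consider the levels at the left, right, bottom and top of the disk. If the first two differ, then $D_\infty$ has no level function and $U_2-U_1^{-1}$ multiplies the weight of $D_0$ by zero. The case where the last two differ is symmetric. Otherwise let $j$ be the top and bottom level and $j'=j-\epsilon$ the left and right level, and put $v=q^ju$, $v'=q^{j'}u$. The two operators in \eqref{band} multiply the weights by $\epsilon\{v\}$ and $-\epsilon\{v'\}$. Passing from $D_0$ to $D_\infty$ raises the Euler characteristic at level $j$ by one and lowers that at level $j'$ by one. It also changes $|D|$ by one, because the levels orient the curves compatibly with the band. So it multiplies the weight by $-\{v\}/\{v'\}$, as required.
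\end{proof}

March\'e conjectured that the KBSM of a closed manifold is the direct sum of a free module of finite rank and torsion modules of a specified kind \cite[Conjecture 1.1]{DW}. Bakshi \cite{Ba} showed that the reducible manifold $\mathbb{RP}^3\#\mathbb{RP}^3$ is a counterexample. The case of $F\times S^1$ was left open in \cite{DW}. The next statement is not used later.

\begin{proposition}\label{marche}
If $F$ is closed of genus $g\ge3$, the quotient of $\Sk(F\times S^1)$ by its torsion is not finitely generated. In particular, March\'e's conjecture fails for $F\times S^1$.
\end{proposition}

\begin{proof}
For $f\in K(u)$, let $\lambda(f)$ be the sum over $j\in\Z$ of the coefficients of $\tau^{4-2g}$ in $f(q^je^\tau)$. This finite sum is unchanged by $u\mapsto qu$. Apply $\lambda$ to the weights and sum over the level functions modulo constants. By Lemma \ref{weights} we obtain an $R$-linear map $\Sk(F\times S^1)\to K$.

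Let $c$ bound a subsurface of genus one, and let $T_n$ be the Chebyshev polynomial with $T_n(t+t^{-1})=t^n+t^{-n}$. For $n\ge1$ the total weight of $T_n(c)$ is
$(-1)^n\{u\}^{3-2g}\big(\{q^nu\}^{-1}+\{q^{-n}u\}^{-1}\big)$.
As $2g-4\geq2$, only $j=0$ contributes to $\lambda$, and the value is
\[
\pm\,2^{4-2g}\,\frac{q^n+q^{-n}}{(q^n-q^{-n})^2}.
\]
These elements have no common denominator, so the image of the map is not finitely generated.
\end{proof}

\section{Kauffman bracket skein module of $D^2\times S^1$}

\noindent We need the skein module of the solid torus as a module over its boundary. Let $\T$ be the $R$-algebra generated by invertible elements $X,Y$ with $XY=qYX$, and put $e_{(n,k)}=A^{-nk}X^kY^n$. The automorphism $a\mapsto\bar a$ that inverts $X$ and $Y$ sends $e_v$ to $e_{-v}=e_v^{-1}$. Let $\T^+$ be its fixed subalgebra.

Let $y$ be a curve parallel to a boundary circle of $F$, oriented with that circle on its left, and let $h$ be the class of the fiber. By Frohman and Gelca \cite{FG}, the skein algebra of the corresponding boundary torus is $\T^+$, and the simple closed curve of class $ny+kh$ is $e_{(n,k)}+e_{(-n,-k)}$. In a product the left factor lies closer to the boundary, in agreement with \eqref{fiber}. The curves $h$, $y$ and $y+h$ generate this algebra \cite{BP}.

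Attach a solid torus with meridian $py+rh$, where $p\geq1$ and $\gcd(p,r)=1$. Put $m=e_{(p,r)}$ and $\mu=m+m^{-1}$, and choose $l=e_w$ with $lm=qml$. Let $J\subset\T^+$ be the right ideal of elements that vanish in the solid torus, so that its skein module is $N=\T^+/J$.

The right module $\widetilde N=\T/(m+1)\T$ has a basis $z_j$ ($j\in\Z$), the classes of the $l^j$, and $z_jm=-q^jz_j$. Let $S_j$ be the Chebyshev polynomials with $S_{j-1}(t+t^{-1})=\{t^j\}/\{t\}$. The longitude acts on $N$ as multiplication by the core, and $\mu$ acts on $S_{j-1}(\text{core})$ by $-q^j-q^{-j}$. These two curves generate $\T^+_K$. Hence $N$ is the submodule of $\widetilde N$ spanned by the elements $z_j-z_{-j}$, with $\emptyset=z_1-z_{-1}$ (compare \cite{FG}). In particular $J$ contains
\[
\mu-\delta=m^{-1}(m+q)(m+q^{-1})\qquad\text{and}\qquad\rho=(m+q)l+(m^{-1}+q)l^{-1}.
\]
The fiber $x$ sends $z_j-z_{-j}$, for $j\geq1$, to a unit times $z_{j+p}-z_{-j-p}$ plus lower terms. So \emph{$N$ is a free $R[x]$-module of rank $p$}.

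From now on, $\kk$ denotes a field equipped with a homomorphism $R\to\kk$. The first lemma is a form of the Morita equivalence between $\T^+$ and $\T\rtimes\Z/2$ (compare \cite{BS}).

\begin{lemma}\label{morita}
Suppose that $q^2\ne1$ in $\kk$. For every left $\T_\kk$-module $W$, multiplication by $l-l^{-1}$ induces an isomorphism $W/JW\to W/(m+1)W$.
\end{lemma}

\begin{proof}
It suffices to show that the map of right modules $\T/J\T\to\widetilde N$, $1\mapsto z_1-z_{-1}$, is bijective over $\kk$. Since $\mu-\delta\in J$, we can write $1=a+b$ in $\T/J\T$, with $am=-qa$ and $bm=-q^{-1}b$. Then $0=(a+b)\rho=(q-q^{-1})(al^{-1}+bl)$. So the elements $al^j$ span $\T/J\T$. They are mapped to the basis elements $z_{j+1}$.
\end{proof}

\begin{lemma}\label{exact}
Let $W'\subset W$ be left $\T_K^+$-modules such that $\mu-\delta$ is injective on $W/W'$. Then $W'/JW'\to W/JW$ is injective.
\end{lemma}

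\begin{proof}
The elements $1$, $l^j+l^{-j}$ and $ml^j+m^{-1}l^{-j}$ $(j\ge1)$ form a basis of $\T^+_K$ as a left $K[\mu]$-module. Acting on $z_1$ they give $z_1$, $z_{1+j}+z_{1-j}$ and $-qz_{1+j}-q^{-1}z_{1-j}$, which form a basis of $\widetilde N_K$. Thus $a\mapsto z_1a$ identifies $\T_K^+/(\mu-\delta)\T_K^+$ with $\widetilde N_K$.

Choose $\varpi\in\T^+_K$ with $z_1\varpi=\frac12(z_1-z_{-1})$. Then $\varpi J\subset(\mu-\delta)\T^+_K$. The involution $z_j\mapsto z_{-j}$ commutes with $\T^+$, so $(z_1-z_{-1})\varpi=z_1-z_{-1}$, that is, $1-\varpi\in J_K$. If $w\in JW\cap W'$, then $\varpi w$ lies in $(\mu-\delta)W\cap W'=(\mu-\delta)W'$. Hence $w=\varpi w+(1-\varpi)w\in JW'$.
\end{proof}

Let $C=R[u]/(u^2-1)$. The algebra $\T$ acts $C$-linearly on $\widetilde E=C[t^{\pm1}]$ by $Yt^n=t^{n+1}$ and $Xt^n=q^nut^n$. The involution $\iota t^n=t^{-n}$ satisfies $\iota a=\bar a\iota$, so $E=C[t+t^{-1}]$ is a $\T^+$-submodule. We have
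\begin{equation}\label{mt}
mt^n=A^{r(2n+p)}u^rt^{n+p}.
\end{equation}
Thus $\mu-\delta$ raises degrees in $E$ by $p$, with invertible leading coefficients. It follows that $E/JE$ is finitely generated over $R$, and that $\mu-\delta$ is injective on $W\otimes_CE$ for every $C$-module $W$. Put
\[
\overline E=C^{(p-1)/2}\quad(p\text{ odd}),\qquad\overline E=C^{p/2-1}\oplus C/(u-1)\quad(p\text{ even}).
\]

\begin{lemma}\label{leg}
If $q^2\neq1$ in $\kk$, then the $C_\kk$-module $(E/JE)_\kk$ is a quotient of $\overline E_\kk$. The two are isomorphic if $\operatorname{char}\kk\ne2$.
\end{lemma}

\begin{proof}
We work over $\kk$, with the $\T^+$-linear map $1+\iota:\widetilde E\to E$. If $\operatorname{char}\kk\neq2$, it is onto with kernel $(1-\iota)\widetilde E$. In characteristic $2$ it is still onto modulo $JE$: there $\delta\ne0$, and every $c\in C$ is congruent to $\delta^{-1}\mu c=\delta^{-1}(1+\iota)mc$.

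So $E/JE$ is a quotient of $\widetilde E/J\widetilde E$. The kernel contains $(1-\iota)\widetilde E$. It also contains $(m+q)lc$ for $c\in C$, since $(1+\iota)(m+q)lc=\rho c$. Apply the isomorphism of Lemma \ref{morita}. It takes the first of these submodules onto the image of $(1+\iota)\widetilde E$, because $l-l^{-1}$ anticommutes with $\iota$. It takes $(m+q)lc$ to $(q^{-1}-q)c$, because $(z_1-z_{-1})(m+q)l=(q^{-1}-q)z_0$. Therefore $E/JE$ is a quotient of
\[
\widetilde E\big/\big((m+1)\widetilde E+(1+\iota)\widetilde E+C\big),
\]
with equality if $\operatorname{char}\kk\neq2$.

By \eqref{mt}, $\widetilde E/(m+1)\widetilde E$ is free over $C$ on the $t^n$, with $n$ taken modulo $p$. In the displayed quotient $t^0$ is killed, and each pair $\pm n$ with $0<n<p/2$ contributes a copy of $C$. If $p$ is even, then $r$ is odd and $t^{-p/2}\equiv-ut^{p/2}$, so $n=p/2$ contributes $C/(u-1)$.
\end{proof}

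\section{Kauffman bracket skein module of $F_{0,3}\times S^1$}

\noindent Put $\Lambda=\Sk(F_{0,3}\times S^1)$, and let $y_1,y_2,y_3$ be the boundary parallel curves, oriented as above. An index $i$ refers to the $i$-th boundary torus. Every simple closed curve in $F_{0,3}$ is trivial or boundary parallel, so $\emptyset$ generates $\Lambda$ over $\T_1^+\otimes\T_2^+\otimes\T_3^+$, as observed in \cite{DKS}.

Let $\M$ consist of the families $\phi=(\phi_d)_{d\in\Z^3}$ in $K(u)$ that satisfy $\phi_{d+(1,1,1)}(u)=\phi_d(qu)$ and are supported on finitely many cosets of $\Z(1,1,1)$. For a diagram $D$, let $\sigma(D)_d$ be the total weight of the level functions that have level $d_i$ next to the $i$-th boundary circle. By Lemma \ref{weights} this defines $\sigma:\Lambda\to\M$.

Denoting by $\varepsilon_i$ the standard basis of $\Z^3$, set
\[
(X_i\phi)_d=q^{d_i}u\,\phi_d,\qquad(Y_i\phi)_d=-\phi_{d-\varepsilon_i},\qquad(\iota\phi)_d(u)=\phi_{-d}(u^{-1}).
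\]
This gives three commuting actions of $\T$, with $\iota a=\bar a\iota$. By the definition of the weights, adding the curve $h$, $y_i$ or $y_i+h$ next to the $i$-th boundary torus acts on $\sigma(D)$ by
\[
X_i+X_i^{-1},\qquad Y_i+Y_i^{-1},\qquad A^{-1}(X_iY_i+X_i^{-1}Y_i^{-1}),
\]
respectively. Hence $\sigma$ is linear over the three algebras $\T_i^+$. The family $\omega=\sigma(\emptyset)$ is supported on $\Z(1,1,1)$, and $\omega_0=1/\{u\}$. Since $\iota\omega=-\omega$, we have $\iota\sigma=-\sigma$.

Let $\M_0\subset\M$ consist of the families with entries in $R[u^{\pm1}]$. It contains $\mathbf 1=(X_i-X_i^{-1})\omega$. Its $R$-basis $e^{(1)}_{(n_1,k)}e^{(2)}_{(n_2,0)}\mathbf 1$ is indexed by the elements $n_1y_1+n_2y_2+kh$ of $H=H_1(F_{0,3}\times S^1)$. The involution $\iota$ permutes this basis as $-1$ acts on $H$. Up to units, the monomial $e^{(i)}_{(n,k)}$ translates it by $ny_i+kh$. Put
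\[
\Lambda_\ab=(1-\iota)\M_0=\{\phi\in\M_0:\iota\phi=-\phi\}.
\]

The entries of any $\phi\in\sigma(\Lambda)$ are finite sums $\phi_d=\sum_jf_{d,j}/\{q^ju\}$ with $f_{d,j}\in R[u^{\pm1}]$. The polynomials $\{q^ju\}$ are pairwise coprime over $K$ and have invertible extreme coefficients. So $f_{d,0}$ is well defined in $C$, and we can put
\[
\res\phi=\sum_df_{d,0}\,(-t_1)^{d_1}(-t_2)^{d_2}(-t_3)^{d_3}\in\widetilde E_1\otimes_C\widetilde E_2\otimes_C\widetilde E_3 .
\]
This map commutes with the $\T_i^+$. By the shift condition, $\res\phi=0$ if and only if $\phi\in\M_0$.

We have $\res\omega=1$ and $(e_{(n,k)}+e_{(-n,-k)})\cdot1=A^{nk}u^k(t^n+t^{-n})$. Thus $Q=\res\sigma(\Lambda)$ is a submodule of $Q'=E_1\otimes_CE_2\otimes_CE_3$, and
\begin{equation}\label{index}
Q'=Q+Ru,\qquad 2u\in Q,\qquad\mu_iQ'\subset Q
\end{equation}
for any meridian $\mu_i$ as in the previous section.

Let $\Lambda^n$ be spanned by the diagrams without crossings that have at most $n$ curves parallel to $y_3$. It is stable under $\T_1^+$ and $\T_2^+$. Parts (a) and (b) below give another proof that $\Lambda$ is free, which is the theorem of \cite{DM}.

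\begin{proposition}\label{pants}
\begin{enumerate}
\item[(a)] $\Lambda^0\cong\T_1^+\otimes_{R[x]}\T_2^+$, where $R[x]$ acts on both factors by right multiplication. Both factors are free over $R[x]$.
\item[(b)] The map $\res\sigma$ induces an isomorphism $\Lambda/\Lambda^0\cong E_1\otimes_CE_2\otimes_C(E_3/C)$, under which $\Lambda^n$ corresponds to the elements of degree at most $n$ in $t_3$.
\item[(c)] There is an exact sequence $0\to\Lambda_\ab\to\Lambda\to Q\to0$ of modules over the three algebras $\T_i^+$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The tensor product maps onto $\Lambda^0$. A basis of $\T^+$ as a right $R[x]$-module is given by $1$, $Y^n+Y^{-n}$ and $Y^nX+Y^{-n}X^{-1}$ ($n\geq1$), and these elements remain independent over $K(X)$. If $a=\sum Y_1^na_n(X_1)$ and $b=\sum Y_2^nb_n(X_2)$, then
\[
(ab\,\omega)_{(n_1,n_2,0)}=\pm a_{n_1}(u)b_{n_2}(u)/\{u\}.
\]
So the composite map from the tensor product to $\M$ is injective. This proves (a), and shows that $\sigma$ is injective on $\Lambda^0$.

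(b) Let $D$ have $n\geq1$ curves parallel to $y_3$ and $n_i$ curves parallel to $y_i$ for $i=1,2$. Remove its trivial circles by \eqref{fiber}. Let $a$ be the side of a $y_3$-curve that faces the central region. We claim that, modulo $\Lambda^{n-1}$, such diagrams are combinations of the elements
\begin{equation}\label{standard}
U_a^e\,y_1^{n_1}y_2^{n_2}y_3^n,\qquad e\in\{0,1\},\quad n_1,n_2\geq0 .
\end{equation}
Apply \eqref{band} to a band joining two adjacent parallel curves, or joining the side $a$ to a curve parallel to $y_1$ or $y_2$. On the right side of the relation, either $n$ decreases, or $n$ is unchanged and $n_1+n_2$ decreases. So, up to units and by induction on $n_1+n_2$, all arrows can be moved to the curve with side $a$. A band from $a$ to itself that separates the first two holes gives $(U_a-U_a^{-1})D\in\Lambda^{n-1}$. This proves the claim.

The elements of $\res\sigma(\Lambda^n)$ have degree at most $n$ in $t_3$. For the element \eqref{standard}, the coefficient of $t_3^n$ is $u^e(t_1+t_1^{-1})^{n_1}(t_2+t_2^{-1})^{n_2}$. These coefficients form an $R$-basis of $E_1\otimes_CE_2$, which proves (b).

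(c) By the above, $\sigma$ is injective, and it identifies the kernel of $\Lambda\to Q$ with $\sigma(\Lambda)\cap\M_0\subset\Lambda_\ab$. Conversely, let $a\in\T_1$ and $c\in\T_2$ be monomials. Since $X_1\omega=X_2\omega$,
\[
(1-\iota)ac\mathbf 1=\big[(a+\bar a)(cX_2+\bar cX_2^{-1})-(aX_1^{-1}+\bar aX_1)(c+\bar c)\big]\omega\in\sigma(\Lambda).\qedhere
\]
\end{proof}

\section{Kauffman bracket skein modules of fillings of $F_{0,3}\times S^1$}

\noindent Let $s\in\{1,2,3\}$, and let $M$ be obtained by filling the first $s$ boundary tori along the slopes $\gamma_i=p_iy_i+r_ih$, where $p_i\ge1$. If $s=3$, we assume that $H_1(M)$ is finite, and we let $\eta$ be the number of orbits of $\pm1$ on it. Put
\[
\nu=\prod_{i\le s}\Big\lfloor\frac{p_i}{2}\Big\rfloor+\prod_{i\le s}\Big\lfloor\frac{p_i-1}{2}\Big\rfloor .
\]
The tensor product over $C$ of the modules $\overline E_i$, $i\le s$, is free of rank $\nu$ over $R$. For $s=3$, the number \eqref{rank} is $\eta+\nu$. For a module $W$ we write $\J W=\sum_{i\le s}J_iW$.

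By the handle sliding lemma \cite{P2}, $\Sk(M)=\Lambda/\Rel$, where $\Rel$ is spanned by the differences between a link and its slides over the curves $\gamma_i$.

\begin{lemma}\label{slides}
$(q^2-1)\Rel\subset\J\Lambda\subset\Rel$.
\end{lemma}

\begin{proof}
The second inclusion holds by the definition of $J_i$. A slide over $\gamma_i$ gives an element $d\tau-d'\tau$. Here $\tau$ is a tangle with two ends on the $i$-th torus, and $d,d'$ are two fixed framed arcs in an outer collar that close it up and are isotopic in the solid torus. This expression respects the skein relations, so we may assume that the diagram of $\tau$ has no crossings.

Suppose that the arc of $\tau$ cuts off a disk from $F_{0,3}$. Then the arc and the contents of this disk lie in a collar that misses the rest of $\tau$, and $d\tau-d'\tau\in J_i\Lambda$. Let $B$ be the span of the tangles of this kind.

Otherwise the arc separates the other two holes. On each of its sides $a,a'$, take a band from the arc to itself that goes around the hole on that side. Surgery along either band gives a tangle in $B$. So \eqref{band} shows that $U_a^2-1$ and $U_{a'}^2-1$ send $\tau$, with any number of arrows on its arc, into $B$. By \eqref{sides}, $(q^2-1)\tau\in B$.
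\end{proof}

When $s\leq2$, we divide $\Sk(M)$ into finitely generated pieces. Let $\Sk^n$ be the image of $\Lambda^n$. For $n\ge1$, the module $\Sk^n/\Sk^{n-1}$ is a quotient of $\Lambda^n/\Lambda^{n-1}\cong E_1\otimes_CE_2$. If $s=2$, we call it a \emph{layer}. If $s=1$, we filter it further by the degree in $t_2$, and call the successive quotients \emph{layers}. In both cases a layer is a quotient of the tensor product over $C$ of the modules $E_i/J_iE_i$, $i\le s$. In particular it is finitely generated.

\begin{proposition}\label{bottom}
If $s\le2$, then $\Sk^0$ is a free $R$-module.
\end{proposition}

\begin{proof}
Put $N_i=\T_i^+/J_i$ for $i\le s$, and $N_2=\T_2^+$ if $s=1$. By Proposition \ref{pants}(a), $\Lambda^0/\J\Lambda^0=N_1\otimes_{R[x]}N_2$, which is free over $R[x]$ and hence over $R$. It maps onto $\Sk^0$, and it suffices to check injectivity over $K$. There $\Sk(M)_K=(\Lambda/\J\Lambda)_K$ by Lemma \ref{slides}.

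By Proposition \ref{pants}(b), $\Lambda/\Lambda^0$ is a direct sum of copies of $E_1\otimes_CE_2$. The element $\mu_1-\delta$ is injective on this module and, if $s=2$, $\mu_2-\delta$ is injective on $(E_1/J_1E_1)\otimes_CE_2$. Now apply Lemma \ref{exact} to each filled torus in turn.
\end{proof}

We next bound the dimensions over fields, first when $A^4\neq1$ and then when $A^4=1$.

\begin{proposition}\label{quantum}
Suppose that $q^2\ne1$ in $\kk$. If $s\le2$, every layer $G$ satisfies $\dim G_\kk\le\nu$. If $s=3$, then $\dim\Sk(M)_\kk\le\eta+\nu$. For $\kk=K$, equality holds in both cases.
\end{proposition}

\begin{proof}
The bound for a layer follows from Lemma \ref{leg}. Over $K$, the map $\res\sigma$ sends $\Sk(M)_K=(\Lambda/\J\Lambda)_K$ to $(Q'/\J Q')_K$. Taking the coefficient of the relevant power of $t_3$, and also of $t_2$ if $s=1$, maps $G_K$ onto $\bigotimes_{i\le s}(E_i/J_iE_i)_K$. This space has dimension $\nu$ by Lemma \ref{leg}.

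Let $s=3$, and work over $\kk$. Lemma \ref{slides} and Proposition \ref{pants}(c) give an exact sequence
\[
\Lambda_\ab/\J\Lambda_\ab\longrightarrow\Sk(M)_\kk\longrightarrow Q/\J Q\longrightarrow0 .
\]
If $\kk=K$, then $Q=Q'$, and three applications of Lemma \ref{exact} show, as in the previous proof, that the first map is injective. It remains to show that the outer terms have dimensions at most $\eta$ and $\nu$, with equality over $K$.

\smallskip\noindent\emph{The right term.} If $\operatorname{char}\kk\ne2$, then $Q_\kk=Q'_\kk$ by \eqref{index}, and Lemma \ref{leg} gives dimension $\nu$. In characteristic $2$ we have $\delta\ne0$, and by \eqref{index} we can define
\[
Q'_\kk\to(Q/\J Q)_\kk,\qquad w\mapsto\delta^{-1}\mu_1w=\delta^{-2}\mu_1\mu_2w=\delta^{-1}\mu_2w .
\]
This map is onto, since its composition with $Q_\kk\to Q'_\kk$ is the projection. The first expression shows that it kills $J_2Q'+J_3Q'$, and the last that it kills $J_1Q'$. So Lemma \ref{leg} bounds the dimension by $\nu$.

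\smallskip\noindent\emph{The left term.} Put $\overline\M=\M_0/\sum_i(m_i+1)\M_0$. The commuting operators $m_i$ translate the basis of $\M_0$, up to units, by the $\gamma_i$. These are linearly independent in $H$ because $H_1(M)$ is finite. So, already over $R$, the module $\overline\M$ is free with a basis indexed by $H_1(M)$, and $\iota$ sends the line indexed by $\gamma$ to the one indexed by $-\gamma$.

By Lemma \ref{morita}, the operator $\prod_i(l_i-l_i^{-1})$ induces an isomorphism $\M_0/\J\M_0\to\overline\M$ over $\kk$. It anticommutes with $\iota$. The map $1-\iota:\M_0\to\Lambda_\ab$ is onto, and its kernel contains $(1+\iota)\M_0$, with equality over $K$. Therefore $\Lambda_\ab/\J\Lambda_\ab$ is a quotient of $\overline\M/(1-\iota)\overline\M$, with equality over $K$. The latter space has dimension at most $\eta$. Its dimension is exactly $\eta$ if $\iota$ acts by $+1$ on each line that it preserves.

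On such a line $\iota$ acts by a unit of $R$ with square $1$, so we may compute the sign at $A=1$. There $\M_0$ is the group ring of $H$, with $y_i$ acting as $-Y_i$, and $\iota$ is the inversion. In $\overline\M$ the element $\gamma_i$ acts as $(-1)^{p_i}m_i=(-1)^{p_i+1}$. So if $2\gamma=\sum c_i\gamma_i$ in $H$, the sign on the line of $\gamma$ is $(-1)^{\sum c_i(p_i+1)}$. Since $\sum c_i\gamma_i\in2H$, the three numbers $c_ip_i$ have the same parity, and $\sum c_ir_i$ is even. If the $c_ip_i$ are odd, then all $p_i+1$ are even. If the $c_ip_i$ are even, then $c_i$ can be odd only when $p_i$ is even and $r_i$ is odd, so $\sum c_i(p_i+1)\equiv\sum c_ir_i\equiv0\pmod 2$. In both cases the sign is $+1$.
\end{proof}

Suppose now that $q^2=1$ in $\kk$. We enlarge $\kk$ so that it contains $\zeta$ with $\zeta^2=-1$. Write
\[
\pi=\pi_1(F_{0,3}\times S^1)=\langle g_1,g_2,g_3\mid g_1g_2g_3\rangle\times\langle h\rangle,
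\]
where $g_i$ represents $y_i$. Let $\OO$ be the skein module of $F_{0,3}\times S^1$ over $\kk$ at the value $A=-1$. By \cite{Bu2,PS}, it is a commutative algebra under disjoint union. It is generated by the elements $\tr g$ $(g\in\pi)$, where $-\tr g$ is any knot in the conjugacy class of $g$, and
\[
\tr1=2,\qquad\tr gg'=\tr g'g,\qquad\tr g\,\tr g'=\tr gg'+\tr g^{-1}g'.
\]
The next lemma uses a variant of the twists in \cite{Bar,Si,Ma2}.

\begin{lemma}\label{twist}
There is a linear isomorphism $\Lambda_\kk\to\OO$ that sends each link to a nonzero multiple of itself. Under it, a slide over $\gamma_i$ becomes the relation
\begin{equation}\label{cslide}
\tr(g_i^{p_i}h^{r_i}g)\,z=\epsilon\,\tr(g)\,z ,
\end{equation}
where $g\in\pi$ and $z$ is a product of traces. The scalar $\epsilon\in\kk^\times$ depends only on $i$ and on the class in $H/2H$ of the link representing $\tr(g)z$.
\end{lemma}

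\begin{proof}
Embed $F_{0,3}\times S^1$ in $S^3$. The writhe $w(L)$ of a framed link is independent of orientations modulo $4$. Put $f(L)=(-1)^{|L|}\zeta^{w(L)}$.

At a positive crossing of $L_+$, the oriented smoothing $L_0$ has writhe $w(L_+)-1$ and one component more or fewer. If the crossing is between different components, $L_\infty$ has one component fewer and writhe $w(L_+)+1$ modulo $4$. Otherwise $L_\infty$ has the same number of components and writhe $w(L_+)-1$ modulo $4$. Hence $f(L_0)=\zeta f(L_+)$ and $f(L_\infty)=\zeta^{-1}f(L_+)$. The same identities follow at a negative crossing, where the roles of the two smoothings are exchanged. Also $f(L\sqcup\bigcirc)=-f(L)$. So $L\mapsto f(L)L$ is an isomorphism from the skein module with parameter $A$ to the one with parameter $\zeta A$.

Since $A^4=1$, iterating this map brings us to the parameter $-1$. A slide over $\gamma_i$ preserves $|L|$ and adds $w(\gamma_i)+2\operatorname{lk}(\gamma_i,L)$ to the writhe. Modulo $4$, this depends only on $i$ and on the class of $L$ in $H/2H$.
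\end{proof}

\begin{lemma}\label{count}
Let $\theta_e$, $e\in\Z/2$, be a basis of a free $\kk[\xi_1,\dots,\xi_s]$-module. For all $i\le s$, $j\in\Z$, $e\in\Z/2$ and all monomials $z$ not involving $\xi_i$, impose a linear relation
\begin{equation}\label{cheb}
S_{j-1}(\xi_i)\,z\,\theta_e=\epsilon\,S_{j-p_i-1}(\xi_i)\,z\,\theta_{e-r_i},
\end{equation}
where $\epsilon\in\kk^\times$ may depend on the relation. The quotient vector space has dimension at most $\nu$.
\end{lemma}

\begin{proof}
Consider $\xi_1^{n_1}\cdots\xi_s^{n_s}\theta_e$ and take $j=n_i+1$. Recall that $S_{-j-1}=-S_{j-1}$. If $j>p_i/2$, then $|j-p_i|<j$, and \eqref{cheb} expresses the monomial by terms of lower degree. If $j=p_i/2$, then $r_i$ is odd, and \eqref{cheb} allows us to replace $e=1$ by $e=0$ modulo lower degree. What remains are the monomials with $e=0$ and all $n_i<\lfloor p_i/2\rfloor$, and those with $e=1$ and all $n_i<\lfloor(p_i-1)/2\rfloor$.
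\end{proof}

\begin{proposition}\label{classical}
The upper bounds of Proposition \ref{quantum} also hold when $q^2=1$ in $\kk$.
\end{proposition}

\begin{proof}
We compute in $\OO$ by means of Lemma \ref{twist}, and put $\xi_i=\tr g_i$. Let $\mathcal A$ be the quotient of the group algebra $\OO[\pi]$ by the relations $g+g^{-1}=\tr g$. The trace identities show that $\tr$ extends to an $\OO$-linear map $\mathcal A\to\OO$. For $j\in\Z$ we have in $\mathcal A$
\begin{equation}\label{power}
g_i^j=S_{j-1}(\xi_i)g_i-S_{j-2}(\xi_i).
\end{equation}

\smallskip\noindent\emph{Layers.} Consider a layer coming from $\Lambda^n/\Lambda^{n-1}$. Put $\theta_e=\tr(h^eg_1g_2)\,\xi_3^{n-1}$, multiplied by the relevant power of $\xi_2$ if $s=1$. By the proof of Proposition \ref{pants}(b), the class of $\theta_e$ modulo $\Lambda^{n-1}$ depends only on the parity of $e$, and the layer is spanned by the products of the $\theta_e$ with monomials in $\xi_1,\dots,\xi_s$. By \eqref{power},
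\[
\tr(g_1^jh^eg_2)\,\xi_2^{n_2}\xi_3^{n-1}\equiv S_{j-1}(\xi_1)\,\xi_2^{n_2}\tr(h^eg_1g_2)\,\xi_3^{n-1}\pmod{\Lambda^{n-1}} .
\]
Thus \eqref{cslide} takes the form \eqref{cheb} for $i=1$.

We must check that this slide is a relation of the layer already over $R$. Cut $F_{0,3}$ along an arc from the third boundary circle to itself that separates the other two. Represent the left side by a diagram whose part around the second hole consists of $n$ parallel arcs and $n_2$ circles, without crossings, and perform the slide in the other part. Every smoothing of either link then has fewer than $n$ curves parallel to $y_3$, or exactly $n$ of them and $n_2$ curves parallel to $y_2$. So both links lie in the required step of the filtration. When $s=2$, the same argument applies to $i=2$. Lemma \ref{count} now gives the bound $\nu$.

\smallskip\noindent\emph{The closed case.} Put $c=g_1g_2-g_2g_1$. The quotient $\mathcal A/\mathcal Ac\mathcal A$ is commutative. So, modulo the ideal $\mathcal K=\tr(\mathcal Ac)$ of $\OO$, the element $\tr g$ depends only on the homology class of $g$. The space $\OO$ is spanned by $1$ and the elements $\tr g$. Modulo $\mathcal K$ and \eqref{cslide}, the line spanned by $\tr g$ depends only on $\pm[g]\in H_1(M)$, and $\tr g$ is a multiple of $1$ if $[g]=0$. Hence the quotient of $\Sk(M)_\kk$ by the image of $\mathcal K$ has dimension at most $\eta$. It remains to show that this image has dimension at most $\nu$.

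The identity $\xi_3-g_1g_2=(\xi_2-g_2)(\xi_1-g_1)$ shows that $g_1g_2+g_2g_1$ is a combination of $1,g_1,g_2$. So $\mathcal A$ is spanned over $\OO$ by the products of the $h^e$ with $1,g_1,g_2,g_1g_2$. Since $h$ is central,
\[
\tr(h^ec)=\tr(h^eg_1c)=\tr(h^eg_2c)=0 .
\]
Therefore $\mathcal K$ is generated by the elements $\theta_e=\tr(h^eg_1g_2c)$.

The $\OO$-linear map $v\mapsto\tr v-v$ inverts group elements, so it reverses products. It sends $c$ to $-c$ and $hc$ to $-hc$, which gives $hc=h^{-1}c$. Thus $\theta_e$ depends only on the parity of $e$. Also $\tr(h^kg)\,c=(h^kg+h^{-k}g^{-1})c=\tr(g)\,h^kc$, so that
\[
\tr(h^kg)\,\theta_e=\tr(g)\,\theta_{e+k}.
\]
Traces of words in $g_1,g_2$ are polynomials in $\xi_1,\xi_2,\xi_3$. It follows that $\mathcal K$ is spanned over $\kk$ by the products of $\theta_0,\theta_1$ with monomials in the $\xi_i$. Finally, \eqref{power} gives
\[
\tr(g_1^jh^eg_2c)=S_{j-1}(\xi_1)\theta_e,\quad\tr(g_2^jh^eg_1c)=-S_{j-1}(\xi_2)\theta_e,\quad\tr(g_3^jh^ec)=-S_{j-1}(\xi_3)\theta_e .
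\]
Each left side is the difference of the traces of two homologous elements of $\pi$, and \eqref{cslide} applies to both with the same $\epsilon$. So the relations \eqref{cheb} hold in $\Sk(M)_\kk$, and Lemma \ref{count} completes the proof.
\end{proof}

\section{Kauffman bracket skein modules of Seifert manifolds}

\noindent We now pass from fields back to $R$.

\begin{lemma}\label{free}
Let $G$ be a finitely generated $R$-module with $\dim G_K=n$ and $\dim G_\kk\le n$ for every residue field $\kk$ of $R$. Then $G$ is free of rank $n$.
\end{lemma}

\begin{proof}
At a maximal ideal $\mathfrak m$, Nakayama's lemma gives a surjection $R_{\mathfrak m}^n\to G_{\mathfrak m}$. Its kernel is torsion free of rank zero, so it vanishes. Thus $G$ is projective. Finitely generated projective modules over a Laurent polynomial ring over a principal ideal domain are free \cite{Sw}.
\end{proof}

\begin{proposition}\label{fillings}
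For every filling $M$ considered in the previous section, $\Sk(M)$ is free. If $s=3$, its rank is $\eta+\nu$.
\end{proposition}

\begin{proof}
If $s\le2$, every layer is free of rank $\nu$, by Propositions \ref{quantum} and \ref{classical} and Lemma \ref{free}. Together with Proposition \ref{bottom}, this gives an exhaustive well-ordered filtration of $\Sk(M)$ with free quotients. So $\Sk(M)$ is free.

If $s=3$, then $M$ fibers over $S^2$ with at most three exceptional fibers, and its Euler number is nonzero because $H_1(M)$ is finite. For such manifolds $\Sk(M)$ is finitely generated over $R$ by \cite[Theorem 1.2]{DKS}. Propositions \ref{quantum} and \ref{classical} and Lemma \ref{free} then apply to $\Sk(M)$ itself.
\end{proof}

\begin{theorem}\label{main}
For a compact connected oriented Seifert manifold $M$, the following are equivalent:
\begin{enumerate}
\item[(1)] $\Sk(M)$ is a free $\Z[A^{\pm1}]$-module;
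\item[(2)] $\Sk(M)$ is torsion free;
\item[(3)] $M$ contains no closed essential surface.
\end{enumerate}
If these conditions hold and $M$ is closed, the rank of $\Sk(M)$ is given by \eqref{rank}.
\end{theorem}

\begin{proof}
Clearly (1) implies (2). The implication from (2) to (3) is the theorem of Belletti and Detcherry \cite{BD} that an orientable Seifert manifold containing a closed orientable incompressible surface, not parallel to the boundary, has torsion in its KBSM. For the two reducible Seifert manifolds, $S^2\times S^1$ and $\mathbb{RP}^3\#\mathbb{RP}^3$, see also \cite{HP2,Mr2}.

Assume (3). Then $M$ has no essential vertical torus. So the base is a sphere with at most three holes and cone points in total, a M\"obius band without cone points, or a projective plane with at most one cone point (see \cite[Chapter VI]{Ja}). In the last two cases $M$ is the twisted $I$-bundle over the Klein bottle, possibly with a solid torus attached. This bundle also fibers over the disk with two cone points of order $2$. Filling it along the new fiber gives $\mathbb{RP}^3\#\mathbb{RP}^3$, which is excluded, so the new fibration extends over $M$.

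In all cases, allowing $p_i=1$, the manifold $M$ is $F_{0,3}\times S^1$ with $s\geq0$ boundary tori filled along slopes other than the fiber. If $s=3$, then $H_1(M)$ is finite, since otherwise $M$ would contain a nonseparating essential surface. Now (1) and the rank follow from Proposition \ref{pants} if $s=0$, and from Proposition \ref{fillings} if $s\geq1$.
\end{proof}

\begin{corollary}
\begin{enumerate}
\item[(a)] Let $M$ be a closed oriented Seifert manifold without essential surfaces. Over every field and for every nonzero value of $A$, the KBSM of $M$ has dimension \eqref{rank}. In particular, $\dim\Sk(M)_K$ equals the dimension of the coordinate ring of the $SL_2(\mathbb C)$-character scheme of $M$, whether or not this scheme is reduced.
\item[(b)] Przytycki's conjecture holds for every compact connected oriented $3$-manifold, without spherical boundary components, whose interior admits no complete hyperbolic metric.
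\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) follows by extension of scalars, since the skein module over $\mathbb C$ at $A=-1$ is that coordinate ring \cite{PS}. For (b), a manifold of this kind without closed essential surfaces is irreducible and has no essential torus. By geometrization it is a Seifert manifold, and Theorem \ref{main} applies.
\end{proof}

\end{document}
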